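\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rmq}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\title{Existence of multi-traveling waves for the Gross-Pitaevskii equation in the plane}
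\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the two dimensional Gross-Pitaevskii equation that split, as $t\to+\infty$, into any number of traveling waves with prescribed distinct velocities. Each wave is required to be linearly stable. This holds for slow vortex pairs, for which the result is therefore unconditional. The waves decay only like $1/|x|$, so they interact at long range. The proof combines an approximate solution of infinite order, obtained by an iteration of Newton type, with a polynomial bound for the linearized flow.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{The Gross-Pitaevskii model}
We consider the equation
\begin{equation}\label{GP}
\mP(\Psi):=i\partial_t\Psi+\Delta\Psi-(|\Psi|^2-1)\Psi=0,\qquad (t,x)\in\R\times\R^2,
\end{equation}
which describes superfluids and Bose-Einstein condensates. The Cauchy problem is globally well-posed \cite{Gerard} in the space of functions with finite energy
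\[
E(\Psi)=\int_{\R^2}\frac12|\nabla\Psi|^2+\frac14(|\Psi|^2-1)^2\,dx .
\]
Away from the zeros of $\Psi$ (the vortices), \eqref{GP} is an Euler-Korteweg system with capillarity proportional to $1/\rho$ and sound speed $\sqrt2$.

The equation has localized traveling waves, computed by Jones and Roberts \cite{JR} and constructed in \cite{BS,BGS}. The slow ones are pairs of vortices of opposite degrees. Our subject is the existence of solutions made of several such waves that move away from each other.

\paragraph{Multi-traveling waves in the literature}
In dimension one, \eqref{GP} is integrable and its chains of dark solitons are stable \cite{BGSm}. For the non-integrable Euler-Korteweg system on the line, multi-traveling waves were constructed by Audiard \cite{Audiard}. He followed the strategy of Ming, Rousset and Tzvetkov for water waves \cite{MRT}, itself related to \cite{Grenier}. In these works, as in those of Martel and Merle on the focusing Schr\"odinger equation \cite{MM06}, the interaction between the waves is exponentially small.

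Algebraic interactions have been treated for the Hartree equation by Krieger, Martel and Rapha\"el \cite{KMR} and by Wu \cite{Wu}, and for the energy critical wave equation by Martel and Merle \cite{MM16} and by Kadar \cite{Kadar}.

For \eqref{GP} in the plane, the motion of several well separated vortices has been described on long but finite time intervals \cite{BJS,JS}, and small dispersive solutions were constructed from $t=+\infty$ in \cite{GNT}. The closest work is that of Chiron and Pacherie \cite{CP1,CP2}. They constructed the branch of slow vortex pairs and proved its nondegeneracy, which they presented as a step towards multi-traveling waves. To our knowledge, no multi-traveling wave of \eqref{GP} has been constructed so far, even with two slow pairs.

\paragraph{The traveling waves}
We write $(a,b)=\Re(\bar ab)$, $\langle f,g\rangle=\int(f,g)$, $\|f\|=\|f\|_{L^2}$ and $\jy=(1+|y|^2)^{1/2}$. A traveling wave is a nonconstant finite energy solution $Q(x-ct)$ of \eqref{GP}, with $c\in\R^2$ and $0<|c|<\sqrt2$. Thus
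\[
-\Delta Q+ic\cdot\nabla Q+n_QQ=0,\qquad n_Q:=|Q|^2-1 .
\]
Gravejat \cite{Gravejat} proved that $Q$ is smooth and that, after multiplication by a constant of modulus one,
\begin{equation}\label{decay0}
|Q-1|\lesssim\jy^{-1},\qquad |\nabla Q|+|n_Q|\lesssim\jy^{-2}.
\end{equation}
We always use this normalization. We check in the appendix that, for all $\alpha\in\N^2$,
\begin{equation}\label{decay}
|\partial^\alpha(Q-1)|\lesssim\jy^{-1-|\alpha|},\qquad|\partial^\alpha(\Re Q-1)|+|\partial^\alpha n_Q|\lesssim\jy^{-2-|\alpha|}.
\end{equation}
In the frame of the wave, the linearized equation is $i\partial_tu=\mH u$, where
\[
\mH u=-\Delta u+ic\cdot\nabla u+n_Qu+2(Q,u)Q .
\]
This operator is $\R$-linear and symmetric, and it vanishes on $\mK=\operatorname{span}_\R(iQ,\partial_1Q,\partial_2Q)$. The Hessian of the action and the differential of the momentum are
\[
B(u)=\langle\mH u,u\rangle,\qquad p(u)=\big(\langle i\partial_1Q,u\rangle,\langle i\partial_2Q,u\rangle\big).
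\]
By lemma \ref{coer}, they extend continuously from $C_c^\infty$ to the space $\mE$ of functions $u\in H^1_{\rm loc}$ such that
\[
\|u\|_\mE^2:=\|\nabla u\|^2+\|(Q,u)\|^2+\|u\|^2_{L^2(|y|<1)}<\infty .
\]
We say that $Q$ is \emph{stable} if the usual second order condition holds (compare \cite{GSS}):
\begin{equation}\label{S}
B(u)>0\quad\text{for all }u\in\mE\setminus\mK\text{ such that }p(u)=0.\tag{S}
\end{equation}

\paragraph{Main result}
Let $Q_1,\dots,Q_N$ be traveling waves with velocities $c_1,\dots,c_N$, and let $x_1^0,\dots,x_N^0\in\R^2$. Since the waves tend to $1$ at infinity, we superpose them by taking their product:
\[
W(t,x)=\prod_{j=1}^NQ_j(x-c_jt-x_j^0).
\]

\begin{theo}\label{main}
Assume that the $Q_j$ are stable and that the $c_j$ are pairwise distinct. For every $\sigma\in\N$, there exist a global finite energy solution $\Psi$ of \eqref{GP} and $T>0$ such that $\Psi-W\in C([T,\infty),H^\sigma)$ and
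\[
\forall\,\epsilon>0,\ \exists\, C_\epsilon,\ \forall\,t\geq T,\qquad\|\Psi(t)-W(t)\|_{H^\sigma}\leq C_\epsilon\,t^{-1+\epsilon}.
\]
\end{theo}

In the appendix we deduce \eqref{S} for slow vortex pairs from the results of \cite{CP1,CP2}. This gives an unconditional statement.

\begin{coro}\label{pairs}
There exists $c_*>0$ such that, for all $N$ and all distinct $c_1,\dots,c_N\in\R^2$ with $0<|c_j|<c_*$, the conclusion of theorem \ref{main} holds when $Q_j$ is the vortex pair of velocity $c_j$.
\end{coro}

\begin{rmq}
No symmetry is imposed. The velocities need not be collinear, and their differences may be arbitrarily small. Theorem \ref{main} allows all subsonic speeds, but \eqref{S} is verified here only for the slow pairs. We make no claim about the uniqueness or the stability of $\Psi$.
\end{rmq}

\begin{rmq}
By \eqref{decay}, the difference between $W$ and $1+\sum_j(Q_j-1)(x-c_jt-x_j^0)$ is $O(t^{-1}\log t)$ in $H^\sigma$. The theorem therefore also holds for the additive superposition.
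\end{rmq}

\paragraph{Scheme of proof}
We use the central idea of \cite{Audiard}. The superposition is corrected repeatedly, by solving linear problems from $t=+\infty$, until its error decays faster than the linearized flow can grow. The growth is controlled by an energy with localized momenta, as in \cite{MMT,MRT,Audiard}. The use of high order approximations against a polynomial growth goes back to \cite{KMR}.

In \cite{Audiard}, the initial error already decays faster than the linearized flow grows, so Newton's algorithm can be started. Here the initial error is of size $t^{-2}$, and our bound on the flow is a power of $t$ with an unspecified exponent. We therefore invert, at each step, only the operators linearized at the \emph{individual} waves, for which the energy is conserved. Three facts make this sufficient.
\begin{itemize}
\item A slowly varying forcing of one wave has a slowly varying response, with almost no loss of decay in time.
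\item This response is spread over a region of size $t$. Its effect on the other waves is thus smaller by a factor $1/t$.
\item The force that it exerts on another wave, which has to be integrated twice in time, is smaller by a further factor $1/t$. The reason is that a uniform flow exerts no force.
\end{itemize}

\paragraph{Plan of the article}
Section \ref{secnot} introduces the function spaces. Section \ref{secenergy} contains the energy estimates for one wave. In section \ref{seclin} we solve the forced linear problem near one wave and bound the linearized flow near several waves. The approximate solution is built in section \ref{secapp}, and the exact one in section \ref{secproof}. The appendix proves \eqref{decay} and the stability of slow pairs.

\section{Notations, functional spaces}\label{secnot}

\paragraph{Conventions}
Functions of time are only considered for $t$ large, and the constants in $\lesssim$ are independent of $t$. The letter $\epsilon$ denotes an arbitrarily small positive number, on which the constants may depend. The dot product of complex vectors is bilinear. The polar form of $B$ is written $B(u,v)$.

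If $\mathcal A$ is the sum of $-\Delta+ic\cdot\nabla$ and of an $\R$-linear multiplication operator, and $\zeta$ is a real function, then
\begin{equation}\label{IMS}
\langle\mathcal A(\zeta u),\zeta u\rangle=\langle\mathcal Au,\zeta^2u\rangle+\int|\nabla\zeta|^2|u|^2 .
\end{equation}
We also use Hardy's inequality in the plane:
\begin{equation}\label{hardy}
\Big\|\frac{u}{\jy\log(2+|y|)}\Big\|\lesssim\|\nabla u\|+\|u\|_{L^2(|y|<1)} .
\end{equation}

\paragraph{Symbol classes}
Set $r=\min(\jy,t)$. For smooth functions $f(t,y)$ and $\xi(t)$ we define
\begin{align*}
f\in S^{q,\nu}&\iff\forall\,\alpha,m,\epsilon,\quad\|r^{\nu-1+|\alpha|}\partial_y^\alpha\partial_t^mf(t)\|\lesssim t^{-q-m+\epsilon},\\
\xi\in\Sigma^q&\iff\forall\,m,\epsilon,\quad|\partial_t^m\xi(t)|\lesssim t^{-q-m+\epsilon}.
\end{align*}
Sobolev's embedding on discs of radius comparable to $r$ shows that, for $f\in S^{q,\nu}$,
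\begin{equation}\label{pointwise}
|\partial_y^\alpha\partial_t^mf|\lesssim t^{-q-m+\epsilon}r^{-\nu-|\alpha|}.
\end{equation}
The following rules are then immediate from $1\leq r\leq t$ and \eqref{decay}.
\begin{itemize}
\item $S^{q,\nu}S^{q',\nu'}\subset S^{q+q',\nu+\nu'}$ and $S^{q+1,\nu}\subset S^{q,\nu+1}\subset S^{q,\nu}$.
\item $\nabla$ and the multiplication by $Q-1$ raise $\nu$ by one, while $\partial_t$ raises $q$ by one.
\item $\nabla Q$ and $n_Q$ belong to $S^{0,2}$, and $f\in S^{q,0}$ implies $\langle f,\nabla Q\rangle\in\Sigma^q$.
\end{itemize}
Corrections of a wave $Q$ will belong to $\mU^q$, and errors to $\mG^q$, where
\begin{align*}
\mU^q&=\{u\in S^{q,0}:\ \Re u\in S^{q,1}\},\\
\mG^q&=\{G\in S^{q,1}:\ \Im G\in S^{q,2},\ \langle G,\nabla Q\rangle\in\Sigma^{q+1}\}.
\end{align*}
The last condition is the improved decay of the force. Note that $(Q,u)\in S^{q,1}$ when $u\in\mU^q$, and that
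\begin{equation}\label{easyG}
S^{q+1,1}\subset\mG^q,\qquad\{f\in S^{q+1,0}\text{ real valued}\}\subset\mG^q .
\end{equation}

\paragraph{Admissible profiles}
Given $(u_j,\xi_j)\in\mU^2\times\Sigma^1$ for $1\leq j\leq N$, with $\xi_j(t)\in\R^2$, we set
\begin{gather*}
x_j(t)=c_jt+x_j^0+\xi_j(t),\qquad y_j=x-x_j(t),\qquad\Psi_j=Q_j(y_j)+u_j(t,y_j),\\
n_j=|\Psi_j|^2-1,\qquad\Psi=\prod_j\Psi_j,\qquad\widehat\Psi_j=\prod_{k\neq j}\Psi_k .
\end{gather*}
We call $\Psi$ an \emph{admissible profile}. The function $Q_j$, and all the objects attached to it, are evaluated at $y_j$. In this variable, $n_j-n_{Q_j}=2(Q_j,u_j)+|u_j|^2\in S^{2,1}$.

Fix $\delta>0$ such that the discs $\{|z-c_j|\leq4\delta\}$ are disjoint. By \eqref{decay} and \eqref{pointwise},
\begin{equation}\label{far}
|\partial_{t,x}^\gamma(\Psi_k-1)|\lesssim t^{-1-|\gamma|},\quad|\partial_{t,x}^\gamma n_k|\lesssim t^{-2-|\gamma|}\qquad\text{where }|x/t-c_k|\geq\delta .
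\end{equation}
There is no loss of $t^\epsilon$ in \eqref{far}, because the contributions of $u_k$ are of lower order.

Finally, we fix smooth real functions $\chi_j$ of $x/t$, constant for $|x/t|$ large, such that
\[
\sum_j\chi_j^2=1,\qquad\chi_j=1\ \text{ on }\ \mathcal C_j:=\{|x/t-c_j|\leq3\delta\}.
\]

\section{Energy estimates}\label{secenergy}

In this section $Q$ is a single traveling wave. The limit of $\mH$ at infinity is
\[
\mH_0u=-\Delta u+ic\cdot\nabla u+2\Re u .
\]
For a disc $D$ of radius $\lambda$, we set
\[
\|f\|_{k,D}=\sum_{|\alpha|\leq k}\lambda^{|\alpha|}\|\partial^\alpha f\|_{L^2(D)},\qquad E_k(u,D)=\lambda^{-1}\|u\|_{k+1,D}+\|\Re u\|_{k,D}.
\]

\begin{lemma}\label{interior}
Let $u$ be smooth, $F=\mH_0u$ and $k\geq1$. If $D'$ is the disc concentric to $D$ with radius $\lambda/2$, then, uniformly in $\lambda$,
\[
E_k(u,D')\lesssim E_{k-1}(u,D)+\|\Re F\|_{k,D}+\lambda\|\Im F\|_{k-1,D}.
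\]
\end{lemma}

\begin{proof}
Since $|c|^2<2$, every $v\in C_c^\infty$ satisfies
\[
\langle\mH_0v,v\rangle=\int|\nabla v|^2-2\Re v\;c\cdot\nabla\Im v+2(\Re v)^2\gtrsim\|\nabla v\|^2+\|\Re v\|^2 .
\]
Take $v=\zeta\partial^\alpha u$ with $|\alpha|=k$, where $\zeta\in C_c^\infty(D)$ equals $1$ on $D'$ and $|\nabla\zeta|\lesssim1/\lambda$. We use \eqref{IMS}, and we integrate by parts once in the term containing $\Im F$. With norms in $L^2(D)$, this gives
\[
\|\nabla v\|^2+\|\Re v\|^2\lesssim\frac{\|\partial^\alpha u\|^2}{\lambda^2}+\|\partial^\alpha\Re F\|\|\Re v\|+\|\nabla^{k-1}\Im F\|\Big(\|\nabla v\|+\frac{\|\partial^\alpha u\|}\lambda\Big).
\]
We multiply by $\lambda^{2k}$ and conclude with Young's inequality.
\end{proof}

The three functions that span $\mK$ are linearly independent. We can thus choose linear forms $\ell_0,\ell_1,\ell_2$, given by scalar products with $C_c^\infty$ functions, that are dual to $iQ,\partial_1Q,\partial_2Q$. We write
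\[
\ell=(\ell_1,\ell_2),\qquad[u]=\inf_{\theta\in\R}\|u-\theta\,iQ\|_\mE .
\]

\begin{lemma}\label{coer}
The space $C_c^\infty$ is dense in $\mE$, and $B,p$ extend continuously to $\mE$. For $v\in\mK$ we have $B(v,\cdot)=0$ and $p(v)=0$. In particular $|B(u)|\lesssim[u]^2$ and $|p(u)|\lesssim[u]$.

If $Q$ is stable, there exist $K,\kappa>0$ such that
\begin{equation}\label{coercive}
\ell(u)=0\ \Longrightarrow\ B(u)+K|p(u)|^2\geq\kappa[u]^2 .
\end{equation}
\end{lemma}

\begin{proof}
Density follows from \eqref{hardy}, by using cutoffs of the form $\zeta(n^{-1}\log\jy)$ with $n\to\infty$ and then mollifying.

The field $J=|Q|^2c-2(iQ,\nabla Q)$ is divergence free by the equation of $Q$, and
\[
\bar Q\,\mH(Q\psi)=-\dv(|Q|^2\nabla\psi)+iJ\cdot\nabla\psi+2|Q|^4\Re\psi .
\]
At infinity, $J\to c$ and $|Q|\to1$. Hence, for $R$ large and $\psi\in C_c^\infty(|y|>R)$,
\begin{equation}\label{exterior}
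B(Q\psi)=\int|Q|^2|\nabla\psi|^2-2\Re\psi\;J\cdot\nabla\Im\psi+2|Q|^4(\Re\psi)^2\ \sim\ \|\nabla\psi\|^2+\|\Re\psi\|^2 .
\end{equation}
By \eqref{hardy} and \eqref{decay}, the right hand side is equivalent to $\|Q\psi\|_\mE^2$. Let $\zeta_0^2+\zeta_1^2=1$, with $\zeta_0$ supported in $|y|<2R$ and $\zeta_1$ supported in $|y|>R$. From \eqref{IMS},
\[
B(u)=B(\zeta_0u)+B(\zeta_1u)-\int(|\nabla\zeta_0|^2+|\nabla\zeta_1|^2)|u|^2 .
\]
Therefore $B$ is continuous on $\mE$, and for $C$ large
\begin{equation}\label{garding}
B(u)+C\|u\|^2_{L^2(|y|<2R)}\sim\|u\|_\mE^2 .
\end{equation}
The continuity of $p$ follows from \eqref{hardy} and $i\partial_kQ=-(\partial_k\Im Q)Q+O(\jy^{-3})$.

For $v\in\mK$, the form $B(v,\cdot)$ vanishes on $C_c^\infty$, hence on $\mE$. Moreover $p(v)=0$, because $2(i\partial_kQ,iQ)=\partial_kn_Q$ and
\begin{equation}\label{jac}
2(i\partial_kQ,\partial_lQ)=\partial_k\big(i(Q-1),\partial_lQ\big)-\partial_l\big(i(Q-1),\partial_kQ\big).
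\end{equation}

To prove \eqref{coercive}, we may subtract a multiple of $iQ$ and assume that $\ell_0(u)=0$. If the inequality fails, there is a sequence such that $\|u_n\|_\mE=1$, $\ell_0(u_n)=0$, $\ell(u_n)=0$, $p(u_n)\to0$ and $\limsup B(u_n)\leq0$. Let $u$ be a weak limit of a subsequence. By \eqref{garding} and Rellich's theorem, $B(u)\leq0$. Since $p(u)=0$, condition \eqref{S} gives $u\in\mK$, and hence $u=0$. This contradicts \eqref{garding} for $u_n$.
\end{proof}

The seminorm $[u]$ does not see constant phases. A small multiple of the $L^2$ norm recovers them, up to a logarithm.

\begin{lemma}\label{loglemma}
Let $u\in H^1$, $\delta'>0$, and let $t$ be large. Then
\begin{align}
\|\nabla u\|+\|\Re u\|+\|r^{-1}u\|&\lesssim(\log t)^2\big([u]+t^{-1}\|u\|\big),\label{log1}\\
\|(Q,u)\|+\|\nabla u\|_{L^2(|y|>\delta't)}+\|\Re u\|_{L^2(|y|>\delta't)}&\lesssim[u]+t^{-1}\|u\|.\label{log2}
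\end{align}
Moreover $\|(Q,u)\|+|\ell(i\mH u)|\lesssim[u]$.
\end{lemma}

\begin{proof}
Write $u=\theta\,iQ+v$ with $\|v\|_\mE=[u]$. The last claim follows from $(Q,u)=(Q,v)$ and $\mH u=\mH v$.

Taking $L^2$ norms on $\{t<|y|<2t\}$ and using \eqref{hardy}, we find $|\theta|\lesssim t^{-1}\|u\|+\log t\,[u]$. Next,
\[
\|r^{-1}u\|\lesssim t^{-1}\|u\|+\log t\,[u]+|\theta|(\log t)^{1/2}.
\]
The remaining bounds follow from $\nabla u=\nabla v+\theta\,i\nabla Q$ and $\Re u=(Q,u)-(Q-1,u)$, together with $\|\nabla Q\|_{L^2(|y|>\delta't)}\lesssim1/t$.
\end{proof}

\section{Linear estimates}\label{seclin}

\subsection{Slow forcing of a traveling wave}

The linearization of $\mP$ with respect to the shape and the position of a wave is
\[
\Lambda(u,\xi)=i\partial_tu-\mH u-i\dot\xi\cdot\nabla Q .
\]

\begin{prop}\label{forced}
Let $Q$ be stable, $q\geq2$ and $G\in\mG^q$. There exists $(u,\xi)\in\mU^q\times\Sigma^{q-1}$ such that $\Lambda(u,\xi)=-G$.
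\end{prop}

\begin{proof}
We may assume that $G$ vanishes for large $t$, provided that our bounds depend only on the constants in the definition of $\mG^q$. Indeed, if $\zeta\in C_c^\infty(\R)$ equals $1$ near $0$, the functions $\zeta(t/n)G$ are bounded in $\mG^q$, and Ascoli's theorem allows us to let $n\to\infty$.

Let $w$ be the solution of $\partial_tw=-i(\mH w-G)$ that vanishes for large $t$. It is smooth in time with values in every Sobolev space. Set $\xi=-\ell(w)$ and $u=w+\xi\cdot\nabla Q$. Then $\ell(u)=0$ and $\Lambda(u,\xi)=-G$.

\medskip\noindent\textit{Step 1: Energy bounds.}
Fix $\bar q\in(1,q)$, and let $A=\sup_tt^{\bar q}[u(t)]$, which is finite. The equation gives
\begin{gather*}
\frac d{dt}p(w)=\langle\nabla Q,G\rangle,\qquad\dot\xi=\ell(i\mH u)-\ell(iG),\\
\frac12\frac d{dt}\|u\|^2=-2\int(Q,u)(iQ,u)+\langle iG+\dot\xi\cdot\nabla Q,u\rangle .
\end{gather*}
We have $p(u)=p(w)$. Integrating from $+\infty$ and using lemma \ref{loglemma}, we obtain
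\begin{equation}\label{params}
|p(u)|\lesssim t^{-\bar q},\qquad|\xi|+\|u\|\lesssim(A+1)t^{1-\bar q}.
\end{equation}
We now use the identity
\[
\frac d{dt}\Big(\frac12B(w)-\langle G,w\rangle\Big)=-\langle\partial_tG,w\rangle .
\]
By \eqref{log1}, \eqref{params} and the definition of $\mG^q$,
\[
|\langle G,w\rangle|\leq\|\Re G\|\|\Re u\|+\|r\Im G\|\|r^{-1}u\|+|\xi||\langle G,\nabla Q\rangle|\lesssim(A+1)t^{-2\bar q}.
\]
The same bound holds for $t\langle\partial_tG,w\rangle$. Hence $|B(u)|=|B(w)|\lesssim(A+1)t^{-2\bar q}$. By \eqref{coercive} we get $A^2\lesssim A+1$, so $A\lesssim1$.

Since $\mH$ does not depend on time, the argument also applies to $\partial_t^mw$, with the source $\partial_t^mG\in\mG^{q+m}$. Thus $\xi$ satisfies the bounds of $\Sigma^{q-1}$, and \eqref{log1} gives
\begin{equation}\label{E0}
\mathbf E_0(\partial_t^mu)\lesssim t^{-q-m+\epsilon},
\end{equation}
where
\[
\mathbf E_k(u)=\sum_{|\alpha|\leq k+1}\|r^{|\alpha|-1}\partial^\alpha u\|+\sum_{|\alpha|\leq k}\|r^{|\alpha|}\partial^\alpha\Re u\| .
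\]

\noindent\textit{Step 2: Space derivatives.}
We write the equation as
\[
\mH_0u=F_1+F_2,\qquad F_1=i\partial_tu-(\mH-\mH_0)u,\quad F_2=G-i\dot\xi\cdot\nabla Q .
\]
Then $\Re F_2$ is bounded in $S^{q,1}$ and $\Im F_2$ in $S^{q,2}$. Moreover
\[
(\mH-\mH_0)u=n_Qu+2(Q-1,u)Q+2(Q-1)\Re u .
\]
The real part of this expression is $O(\jy^{-1})u$, and its imaginary part is $O(\jy^{-2})u+O(\jy^{-1})\Re u$. Each derivative of the coefficients gains a factor $\jy^{-1}$.

Let $D$ be a disc whose radius $\lambda$ is one tenth of the value of $r$ at its center. Since $\lambda\leq t$,
\[
\|\Re F_1\|_{k,D}+\lambda\|\Im F_1\|_{k-1,D}\lesssim E_{k-1}(u,D)+tE_{k-1}(\partial_tu,D).
\]
We choose such discs with bounded overlap, so that the discs $D'$ cover the plane. Summing the squares of the estimates of lemma \ref{interior}, we find
\[
\mathbf E_k(u)\lesssim\mathbf E_{k-1}(u)+t\,\mathbf E_{k-1}(\partial_tu)+t^{-q+\epsilon}.
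\]
The same holds for $\partial_t^mu$, with $q+m$ in place of $q$. By induction on $k$, \eqref{E0} holds for every $\mathbf E_k$. These are the bounds of $\mU^q$.
\end{proof}

\subsection{Stability near multiple traveling waves}

Let $\Psi$ be an admissible profile built on stable waves, and let $n=|\Psi|^2-1$. The linearized equation is
\begin{equation}\label{lin}
\partial_th=-i\mL h,\qquad\mL h=-\Delta h+nh+2(\Psi,h)\Psi .
\end{equation}
The function $\Psi$ and all its derivatives are bounded, so \eqref{lin} has a propagator $R(t,s)$ on every Sobolev space.

\begin{theo}\label{growth}
Assume that $\|\mP(\Psi)\|_{H^2}\lesssim t^{-2}$. For every odd $\sigma\geq1$ there exist $\mu,T>0$ such that
\[
\|R(t,s)h\|_{H^\sigma}\lesssim s^\mu\|h\|_{H^\sigma},\qquad T\leq t\leq s .
\]
\end{theo}

We first collect some bounds on $\Psi$. In this subsection $r=\min(t,\min_j\langle y_j\rangle)$, and
\[
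V=\sum_jc_j\chi_j^2,\qquad D_t=\partial_t+V\cdot\nabla,\qquad\omega=t^{-3}+t^{-3/2}r^{-2}.
\]
The derivatives of order $k\geq1$ of $V$ are $O(t^{-k})$. They are supported in the region $\mathcal X$ where $|x/t-c_j|\geq\delta$ for all $j$.

On $\mathcal C_j$ we have $V=c_j$. Therefore, with $\partial_t$ taken at fixed $y_j$ on the right hand sides,
\[
D_t\Psi_j=\partial_tu_j-\dot\xi_j\cdot\nabla\Psi_j,\qquad D_tn_j=\partial_t(n_j-n_{Q_j})-\dot\xi_j\cdot\nabla n_j .
\]
Together with \eqref{pointwise} and \eqref{far}, this yields
\begin{align}
&|\Psi-Q_j|\lesssim t^{-1},\quad|n-n_{Q_j}|\lesssim t\omega&&\text{on }\operatorname{supp}\chi_j,\label{P1}\\
&|D_t\Psi|\lesssim t^{-2}+\omega,\quad|D_tn|\lesssim\omega&&\text{on }\R^2,\label{P2}\\
&|D_t\nabla\Psi|\lesssim\omega&&\text{on }\mathcal C_j.\label{P3}
\end{align}

Next we define approximate translation modes. Let $\varphi_j$ be a smooth function of $x/t$, equal to $1$ for $|x/t-c_j|\leq\delta$ and to $0$ for $|x/t-c_j|\geq2\delta$. Set
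\[
Y_j=\varphi_j\nabla\Psi,\qquad Z_j=(\partial_t+i\mL)Y_j .
\]
Differentiating the definition of $\mP(\Psi)$ gives $(\partial_t+i\mL)\nabla\Psi=-i\nabla\mP(\Psi)$, so
\[
Z_j=(\partial_t\varphi_j-i\Delta\varphi_j)\nabla\Psi-2i(\nabla\varphi_j\cdot\nabla)\nabla\Psi-i\varphi_j\nabla\mP(\Psi).
\]
The first two terms and their gradients are $O(t^{-3})$, on a set of area $O(t^2)$. With \eqref{far} and \eqref{P3} we get
\begin{equation}\label{YZ}
\|Z_j\|_{H^1}\lesssim t^{-2},\qquad|D_tY_j|\lesssim\omega\mathbf 1_{\mathcal C_j},\qquad\|Y_j-\nabla Q_j\|+\|Y_j-\chi_j\nabla Q_j\|\lesssim t^{-1}.
\end{equation}

Finally, we denote by $B_j,p_j,\ell^j,[\cdot]_j$ the objects of section \ref{secenergy} attached to $Q_j$, and we introduce the Hilbert norm
\[
\nn{w}^2=\sum_j[\chi_jw]_j^2+t^{-2}\|w\|^2 .
\]
Lemma \ref{loglemma} and \eqref{P1} show that $t^{-1}\|w\|_{H^1}\lesssim\nn w\lesssim\|w\|_{H^1}$, and that
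\begin{gather}
\|(\Psi,w)\|+\|\nabla w\|_{L^2(\mathcal X)}+\|\Re w\|_{L^2(\mathcal X)}\lesssim\nn w,\label{N1}\\
\int t\omega|w|^2\lesssim t^{-2}\|w\|^2+t^{-1/4}\nn w^2\lesssim\nn w^2 .\label{N2}
\end{gather}

\begin{proof}[Proof of theorem \ref{growth}]
By density we may assume that the solution $h$ of \eqref{lin} belongs to all Sobolev spaces. By \eqref{YZ}, the matrix $\ell^j(Y_j)$ equals $I+O(1/t)$, and $\ell^j(Y_k)=0$ for $k\neq j$. There is thus a unique decomposition
\[
h=w+\sum_j\beta_j\cdot Y_j,\qquad\beta_j(t)\in\R^2,\qquad\ell^j(w)=0\ \text{ for all }j .
\]
We set $M^2=\nn w^2+t^{-2}|\beta|^2$, so that $t^{-1}\|h\|_{H^1}\lesssim M\lesssim\|h\|_{H^1}$. The function $w$ solves
\begin{equation}\label{eqw}
\partial_tw=-i\mL w+f,\qquad f=-\sum_j\big(\dot\beta_j\cdot Y_j+\beta_j\cdot Z_j\big).
\end{equation}
Let $\mathcal D=V\cdot\nabla+\frac12\dv V$, which is skew-symmetric. Define
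\[
\mB(w)=\langle(\mL+i\mathcal D)w,w\rangle=\langle\mL w,w\rangle+\int V\cdot(i\nabla w,w),\qquad\pi_j=\langle iY_j,h\rangle\in\R^2 .
\]

\noindent\textit{Step 1: A coercive functional.}
By \eqref{IMS}, \eqref{P1} and \eqref{N2}, every $w\in H^1$ satisfies
\[
\mB(w)=\sum_jB_j(\chi_jw)+O\big(t^{-1}\|w\|\,\nn w+t^{-1/4}\nn w^2\big).
\]
In particular $|\mB(w)|\lesssim\nn w^2$, and by polarization
\begin{equation}\label{Bcont}
|\mB(w,w')|\lesssim\nn w\,\nn{w'} .
\end{equation}
Since $p_j$ vanishes on $\partial_1Q_j$ and $\partial_2Q_j$, \eqref{YZ} gives
\[
|\pi_j-p_j(\chi_jw)|\lesssim t^{-1}(\|w\|+|\beta|).
\]
We apply \eqref{coercive} to each $\chi_jw$. For $K'$ large, and then $t$ large, we obtain
\[
\mathcal F:=\mB(w)+2K\sum_j|\pi_j|^2+K't^{-2}\big(\|w\|^2+|\beta|^2\big)\sim M^2 .
\]

\noindent\textit{Step 2: Control of the parameters.}
Differentiating $\ell^j(w)=0$ gives $\ell^j(\partial_tw+\dot x_j\cdot\nabla w)=0$. On the support of $\ell^j$, the operator $\mL+ic_j\cdot\nabla$ differs from $\mH_j$ by a multiplication of size $O(1/t)$. Hence, by lemma \ref{loglemma},
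\[
|\dot\beta_j|\lesssim|\ell^j(i\mH_jw)|+t^{-1}\|w\|+t^{-2}|\beta|\lesssim M .
\]
From \eqref{eqw} and \eqref{N1},
\[
\Big|\frac d{dt}\|w\|^2\Big|\lesssim\big(\|(\Psi,w)\|+\|f\|\big)\|w\|\lesssim tM^2 .
\]
Since $\mL$ is symmetric, $\dot\pi_j=\langle iZ_j,h\rangle$, so $|\dot\pi_j|\lesssim t^{-2}\|h\|\lesssim M/t$. The last two terms of $\mathcal F$ therefore have derivatives $O(M^2/t)$.

\medskip\noindent\textit{Step 3: Control of $\mB$.}
Using \eqref{eqw} and integrating by parts, we find
\begin{align*}
\frac d{dt}\mB(w)={}&\int(D_tn)|w|^2+4(\Psi,w)(D_t\Psi,w)\\
&+\int-2\sum_{k,l}\partial_kV_l\,(\partial_kw,\partial_lw)+\frac12(\Delta\dv V)|w|^2\\
&+\int\partial_tV\cdot(i\nabla w,w)\ +\ 2\mB(w,f).
\end{align*}
The first line is $O(M^2/t)$ by \eqref{P2}, \eqref{N1} and \eqref{N2}. So is the second, by \eqref{N1}. In the third line,
\[
\int\partial_tV\cdot(i\nabla w,w)=-\int_{\mathcal X}\Re w\,\big(2\partial_tV\cdot\nabla\Im w+(\dv\partial_tV)\Im w\big)=O(M^2/t).
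\]
By \eqref{Bcont} and \eqref{YZ}, $|\mB(w,\beta_j\cdot Z_j)|\lesssim M|\beta|t^{-2}\lesssim M^2/t$.

It remains to bound $\mB(w,Y_j)$. On the support of $Y_j$ we have $\mathcal D=c_j\cdot\nabla$, so $(\mL+i\mathcal D)Y_j=i(D_tY_j-Z_j)$. Since $\int_{\mathcal C_j}\omega\lesssim1/t$,
\[
|\mB(w,Y_j)|\lesssim\Big(\int_{\mathcal C_j}\omega\Big)^{1/2}\Big(\int\omega|w|^2\Big)^{1/2}+t^{-2}\|w\|\lesssim M/t .
\]
As $|\dot\beta|\lesssim M$, this proves that $|\frac d{dt}\mB(w)|\lesssim M^2/t$.

\medskip\noindent\textit{Conclusion.}
We have shown that $|\dot{\mathcal F}|\leq C\mathcal F/t$. Hence $M(t)\lesssim(s/t)^{C/2}M(s)$ for $T\leq t\leq s$, which proves the theorem for $\sigma=1$.

Assume that it holds in $H^\sigma$ with exponent $\mu$. The function $\partial_th=-i\mL h$ solves \eqref{lin} with the source $-i(\partial_t\mL)h$, and $\partial_t\mL$ is uniformly bounded on $H^\sigma$. Duhamel's formula gives $\|\mL h(t)\|_{H^\sigma}\lesssim s^{2\mu+1}\|h(s)\|_{H^{\sigma+2}}$. Since $\|h\|_{H^{\sigma+2}}\lesssim\|\mL h\|_{H^\sigma}+\|h\|_{H^\sigma}$, the theorem holds in $H^{\sigma+2}$.
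\end{proof}

\section{Construction of an approximate solution}\label{secapp}

\begin{theo}\label{approx}
Under the assumptions of theorem \ref{main}, there exists an admissible profile $\Psi^a$ such that $\|\mP(\Psi^a)\|_{H^\sigma}\lesssim t^{-q}$ for all $\sigma$ and all $q$.
\end{theo}

We start by distributing the error of an admissible profile $\Psi$ among the waves. For a function $\Phi$, let
\[
\mathcal N_\Phi(u)=2(\Phi,u)u+|u|^2(\Phi+u).
\]
By \eqref{far}, the $\Psi_k$ with $k\neq j$ do not vanish on $\operatorname{supp}\chi_j$. Expanding the product and using $\sum\chi_j^2=1$, we get
\begin{equation}\label{split}
\mP(\Psi)=\sum_j\widehat\Psi_j\,G_j(t,y_j),
\end{equation}
where, as a function of $(t,y_j)$,
\begin{align}
G_j&=\Lambda_j(u_j,\xi_j)-i\dot\xi_j\cdot\nabla u_j-\mathcal N_{Q_j}(u_j)+I_j,\label{Gj}\\
I_j&=2\sa\cdot\nabla\Psi_j-\sbb\,n_j\Psi_j+\sd\,\Psi_j .\nonumber
\end{align}
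The first three terms of \eqref{Gj} add up to $\mP(\Psi_j)$. The coefficients of $I_j$ describe the other waves:
\begin{gather*}
\sa=\chi_j^2\sum_{k\neq j}\frac{\nabla\Psi_k}{\Psi_k},\qquad\sbb=\chi_j^2\Big(\prod_{k\neq j}(1+n_k)-1\Big),\\
\sd=\chi_j^2\Big(2\sum_{\substack{k<l\\k,l\neq j}}\frac{\nabla\Psi_k}{\Psi_k}\cdot\frac{\nabla\Psi_l}{\Psi_l}+\sum_{k\neq j}n_k\Big)-\sbb .
\end{gather*}
Note that $\sd$ is a polynomial in the $\nabla\Psi_k/\Psi_k$ and the $n_k$, $k\neq j$, multiplied by $\chi_j^2$, and that all its terms have degree at least two.

The next lemma is the cancellation of the force.

\begin{lemma}\label{force}
Let $\sa$ be a complex vector field and $\sbb$ a real function. Assume that $\sa,\sbb\in S^{q,0}$ and that $\Re\sa,\nabla\sa,\nabla\sbb\in S^{q+1,0}$. Then $2\sa\cdot\nabla Q-\sbb\,n_QQ\in\mG^q$.
\end{lemma}

\begin{proof}
This function belongs to $S^{q,2}$, so we only have to study its scalar product with $\partial_lQ$. The term $\Re\sa\cdot\nabla Q$ is covered by \eqref{easyG}. The other terms contribute
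\[
2\sum_k\int\Im\sa_k\,(i\partial_kQ,\partial_lQ)-\frac14\int\sbb\,\partial_l(n_Q^2).
\]
We use \eqref{jac} and integrate by parts. The result is a sum of integrals of $\nabla\sa$ and $\nabla\sbb$ against time independent functions that are $O(\jy^{-3})$. It therefore belongs to $\Sigma^{q+1}$.
\end{proof}

We now show that the $\Lambda_j$ are, up to a gain of $1/t$, the differential of the error.

\begin{lemma}\label{taylor}
(i) If $u_k=0$ and $\xi_k=0$ for all $k$, then $G_j\in\mG^2$.

(ii) Let $(u,\xi)$ define an admissible profile, and let $(v_k,\eta_k)\in\mU^q\times\Sigma^{q-1}$ for all $k$, with $q\geq2$. Then
\[
G_j(u+v,\xi+\eta)-G_j(u,\xi)-\Lambda_j(v_j,\eta_j)\in\mG^{q+1}.
\]
\end{lemma}

\begin{proof}
Fix $j$. We drop this index from $Q_j,u_j,v_j,\xi_j,\eta_j$ when there is no ambiguity. The pairs $(u+\tau v,\xi+\tau\eta)$, $0\leq\tau\leq1$, define admissible profiles with uniform bounds. We denote by a prime the derivative in $\tau$ at fixed $(t,y_j)$. For (ii) it suffices to show that $G_j'-\Lambda_j(v,\eta)$ is bounded in $\mG^{q+1}$, uniformly in $\tau$. We write $(u,\xi)$ for the current point of the segment.

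\medskip\noindent\textit{Step 1: The coefficients.}
Let $\Omega(t)=\{x:\ |x/t-c_k|\geq\delta\text{ for all }k\neq j\}$. Let $X^q$ be the class of functions such that
\[
\|\partial_{t,x}^\gamma f\|_{L^2(\Omega(t))}\lesssim t^{1-q-|\gamma|+\epsilon}\quad\text{for all }\gamma,\epsilon .
\]
By Sobolev's embedding at scale $t$, such functions satisfy $|\partial_{t,x}^\gamma f|\lesssim t^{-q-|\gamma|+\epsilon}$. We deduce the following properties.
\begin{itemize}
\item $X^qX^{q'}\subset X^{q+q'}$, derivatives raise $q$ by one, and $X^q$ is preserved by multiplication by $\Psi_k^{\pm1}$ for $k\neq j$.
\item For $k\neq j$, a function of class $S^{q,\nu}$ in the variable $y_k$ belongs to $X^{q+\nu}$, since $\min(\langle y_k\rangle,t)\sim t$ on $\Omega(t)$.
\item A function in $X^q$ that vanishes outside $\operatorname{supp}\chi_j$ is of class $S^{q,0}$ in the variable $y_j$. To see this, use the pointwise bound for $|y_j|\leq t$ and the $L^2$ bound for $|y_j|\geq t$.
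\end{itemize}
For $k\neq j$ we thus have $\nabla\Psi_k/\Psi_k\in X^2$ and $n_k\in X^2$. Moreover
\begin{align*}
\Psi_k'&=v_k+(\eta_j-\eta_k)\cdot\nabla\Psi_k\in X^q,\\
n_k'&=2(\Psi_k,v_k)+(\eta_j-\eta_k)\cdot\nabla n_k\in X^{q+1}.
\end{align*}
We also have
\[
\Big(\frac{\nabla\Psi_k}{\Psi_k}\Big)'=\nabla\frac{\Psi_k'}{\Psi_k},\qquad\Re\frac{\nabla\Psi_k}{\Psi_k}=\frac12\nabla\log(1+n_k),\qquad(\chi_j^2)'=\eta_j\cdot\nabla\chi_j^2,
\]
and multiplication by $(\chi_j^2)'$ raises the index by $q$. It follows that
\begin{align*}
&\sa,\sbb\in X^2,&&\Re\sa\in X^3,&&\sd\in X^4,\\
&\sa',\sbb'\in X^{q+1},&&\Re\sa'\in X^{q+2},&&\sd'\in X^{q+3}.
\end{align*}
In case (i), $G_j=2\sa\cdot\nabla Q-\sbb\,n_QQ+\sd\,Q$, with $\sd\,Q\in S^{4,0}\subset S^{3,1}$. We conclude by lemma \ref{force} and \eqref{easyG}.

\medskip\noindent\textit{Step 2: The interaction.}
We split $I_j'$ into four groups:
\begin{align*}
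I_j'={}&\big[2\sa'\cdot\nabla Q-\sbb'n_QQ\big]+\big[2\sa'\cdot\nabla u-\sbb'(n_j\Psi_j-n_QQ)\big]\\
&+\big[2\sa\cdot\nabla v-\sbb\,(n_j\Psi_j)'\big]+\big[\sd'\Psi_j+\sd\,v\big].
\end{align*}
The first group is in $\mG^{q+1}$ by lemma \ref{force}. The functions $\nabla u$ and $n_j\Psi_j-n_QQ$ belong to $S^{2,1}$. The functions $\nabla v$ and $(n_j\Psi_j)'=2(\Psi_j,v)\Psi_j+n_jv$ belong to $S^{q,1}$. The other three groups are therefore in $S^{q+3,1}$, $S^{q+2,1}$ and $S^{q+3,0}$ respectively. These classes are contained in $S^{q+2,1}\subset\mG^{q+1}$.

\medskip\noindent\textit{Step 3: The self-interaction.}
Up to a sign, the remaining part of $G_j'-\Lambda_j(v,\eta)$ is
\[
i\dot\eta\cdot\nabla u+i\dot\xi\cdot\nabla v+2(Q,u)v+2(Q,v)u+|u|^2v+2(u,v)(Q-1+u)+2(u,v).
\]
We recall that $\dot\xi\in\Sigma^2$, $\dot\eta\in\Sigma^q$ and $u\in S^{2,0}\subset S^{1,1}$. All the terms but the last belong to $S^{q+2,1}$. The last one is real and belongs to $S^{q+2,0}$. By \eqref{easyG}, the sum is in $\mG^{q+1}$.
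\end{proof}

\begin{proof}[Proof of theorem \ref{approx}]
\textit{Step 1: Iteration.}
We start from $(u^2,\xi^2)=0$, so that $G_j(u^2,\xi^2)\in\mG^2$ by lemma \ref{taylor}. Assume that $(u^q,\xi^q)$ is admissible and that $G_j(u^q,\xi^q)\in\mG^q$ for all $j$. Proposition \ref{forced} provides $(v_j^q,\eta_j^q)\in\mU^q\times\Sigma^{q-1}$ such that
\[
\Lambda_j(v_j^q,\eta_j^q)=-G_j(u^q,\xi^q).
\]
We set $(u^{q+1},\xi^{q+1})=(u^q+v^q,\xi^q+\eta^q)$. By lemma \ref{taylor}, $G_j(u^{q+1},\xi^{q+1})\in\mG^{q+1}$.

\medskip\noindent\textit{Step 2: Summation.}
We proceed as in Borel's lemma. Let $\zeta$ be smooth, with $\zeta(t)=0$ for $t\leq1$ and $\zeta(t)=1$ for $t\geq2$, and set
\[
(u,\xi)=\sum_{q\geq2}\zeta(t/T_q)(v^q,\eta^q).
\]
We choose $T_q\to\infty$ so large that, for $q\geq3$, the term of index $q$ satisfies the bounds of $\mU^{q-1}\times\Sigma^{q-2}$ with $\epsilon=0$ and constant $2^{-q}$, for all derivatives of order at most $q$. Then $(u-u^q,\xi-\xi^q)\in\mU^q\times\Sigma^{q-1}$ for every $q$.

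The operator $\Lambda_j$ maps $\mU^q\times\Sigma^{q-1}$ into $S^{q,1}$. Lemma \ref{taylor} thus gives $G_j(u,\xi)\in S^{q,1}$ for every $q$. By \eqref{split}, the profile $\Psi^a$ associated with $(u,\xi)$ has the required property.
\end{proof}

\section{Proof of the main result}\label{secproof}

We may assume that $\sigma\geq3$ is odd. Let $\Psi^a$ be given by theorem \ref{approx}, and let $R(t,s)$ and $\mu$ be given by theorem \ref{growth} for this profile. The function $\Psi^a+h$ solves \eqref{GP} if and only if
\[
\partial_th=-i\mL h-i\big(\mathcal N_{\Psi^a}(h)-\mP(\Psi^a)\big).
\]
We look for a fixed point of the map
\[
\Gamma h(t)=\int_t^\infty R(t,s)\Big[i\big(\mathcal N_{\Psi^a}(h)-\mP(\Psi^a)\big)(s)\Big]\,ds
\]
in the unit ball of the space of functions $h\in C([T,\infty),H^\sigma)$ such that
\[
\|h\|_*:=\sup_{t\geq T}t^{\mu+2}\|h(t)\|_{H^\sigma}<\infty .
\]
The space $H^\sigma$ is an algebra, and $\|\mP(\Psi^a)(s)\|_{H^\sigma}\lesssim s^{-2\mu-4}$. Moreover
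\[
\int_t^\infty s^\mu s^{-2\mu-4}\,ds\leq t^{-\mu-3}.
\]
Hence, for $h,\tilde h$ in this ball,
\[
\|\Gamma h\|_*\lesssim T^{-1},\qquad\|\Gamma h-\Gamma\tilde h\|_*\lesssim T^{-1}\|h-\tilde h\|_* .
\]
For $T$ large, $\Gamma$ has a fixed point $h$. Then $\Psi=\Psi^a+h$ is a finite energy solution of \eqref{GP} on $[T,\infty)$. It extends to $t\in\R$ by \cite{Gerard}.

It remains to compare $\Psi^a$ with $W$. The $j$-th factors of these two products differ by
\[
u_j(t,y_j)+Q_j(y_j)-Q_j(y_j+\xi_j).
\]
Since $u_j\in S^{2,0}$, $\xi_j\in\Sigma^1$ and $\nabla Q_j\in H^\sigma$, this difference is $O(t^{-1+\epsilon})$ in $H^\sigma$. All the factors are bounded together with their derivatives, so $\|\Psi^a-W\|_{H^\sigma}\lesssim t^{-1+\epsilon}$. This proves theorem \ref{main}. Corollary \ref{pairs} follows from proposition \ref{slow} below. \qed

\appendix
\section{Complements on traveling waves}

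\paragraph{Decay of the derivatives}
We deduce \eqref{decay} from \eqref{decay0}. The function $u=Q-1$ solves
\[
\mH_0u=F:=-|u|^2-(2\Re u+|u|^2)u .
\]
Let $D$ be a disc centered at a distant point $y_0$, with radius $\lambda\sim|y_0|$ and $\lambda\leq|y_0|/2$. On $D$ we have $|u|\lesssim\lambda^{-1}$ and $|\Re u|+|\nabla u|\lesssim\lambda^{-2}$, so $E_0(u,D)\lesssim\lambda^{-1}$. The scale invariant product estimate
\[
\|fg\|_{k,D}\lesssim\|f\|_{L^\infty(D)}\|g\|_{k,D}+\|g\|_{L^\infty(D)}\|f\|_{k,D}
\]
gives $\|\Re F\|_{k,D}+\lambda\|\Im F\|_{k-1,D}\lesssim E_{k-1}(u,D)$. Applying lemma \ref{interior} $k$ times, we get $E_k(u,D_k)\lesssim\lambda^{-1}$ on the concentric disc $D_k$ of radius $2^{-k}\lambda$. Sobolev's embedding yields the bounds on $Q-1$ and $\Re Q-1$ in \eqref{decay}. The bound on $n_Q=2\Re u+|u|^2$ follows.

\paragraph{The slow vortex pairs}
Let $\mE_0=\{u\in\mE:\ \int|n_Q||u|^2<\infty\}$. This is the energy space used by Chiron and Pacherie. In our notation, and after a rotation, their results read as follows.

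\begin{theo}[\cite{CP1,CP2}]\label{CP}
There exists $c_*>0$ such that, for every unit vector $e$, there is a $C^1$ branch of traveling waves with velocities $\mathsf c\,e$, $0<\mathsf c<c_*$. Each wave $Q$ of the branch consists of two vortices of degrees $\pm1$, and has the following properties.
\begin{enumerate}
\item[(a)] The negative spectrum of $\mH$ on $L^2$ consists of one simple eigenvalue.
\item[(b)] The solutions of $\mH u=0$ in $\mE_0$ are the linear combinations of $\partial_1Q$ and $\partial_2Q$.
\item[(c)] The derivative $Z=\partial_{\mathsf c}Q$ belongs to $\mE_0$, solves $\mH Z=-ie\cdot\nabla Q$, and satisfies $\langle\mH Z,Z\rangle<0$. In other words, the momentum decreases along the branch.
\end{enumerate}
\end{theo}

\begin{prop}\label{slow}
A traveling wave that satisfies (a), (b) and (c) is stable.
\end{prop}

\begin{proof}
By density, $B(Z,u)=-e\cdot p(u)$ for all $u\in\mE$. In particular $B(Z)<0$. By (a) and density, $B$ is not negative definite on any plane of $\mE$. It is therefore nonnegative on the hyperplane $\Pi=\{u:\ B(Z,u)=0\}$, which contains $\ker p$.

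Let $u\in\ker p$ satisfy $B(u)=0$. By the Cauchy-Schwarz inequality, $B(u,\cdot)$ vanishes on $\Pi$. It also vanishes on $Z$, hence on $\mE$, and $\mH u=0$. In view of (b), it suffices to find $\theta\in\R$ such that $u-\theta\,iQ\in\mE_0$.

Let $R$ be as in \eqref{exterior}, and set $\psi=u/Q$ for $|y|>R$. For $\lambda\geq2R$, define
\[
g(\lambda)=\int_{|y|>\lambda}|\nabla\psi|^2+(\Re\psi)^2,\qquad A_\lambda=\{\lambda<|y|<2\lambda\},
\]
and let $\theta_\lambda$ be the mean value of $\Im\psi$ on $A_\lambda$. We apply \eqref{IMS} to $u-\theta_\lambda iQ$, with a cutoff equal to $0$ for $|y|\leq\lambda$ and to $1$ for $|y|\geq2\lambda$. Both \eqref{IMS} and \eqref{exterior} extend to this situation by density. With Poincar\'e's inequality we obtain
\[
g(2\lambda)\lesssim\lambda^{-2}\int_{A_\lambda}|\psi-i\theta_\lambda|^2\lesssim g(\lambda)-g(2\lambda).
\]
Hence $g(\lambda)\lesssim\lambda^{-2a}$ for some $a>0$. Poincar\'e's inequality also gives $|\theta_{2\lambda}-\theta_\lambda|\lesssim\lambda^{-a}$. Along $\lambda=2^kR$, the means $\theta_\lambda$ therefore converge to some $\theta$, and
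\[
\int_{A_\lambda}|y|^{-2}|\psi-i\theta|^2\lesssim\lambda^{-2a}.
\]
Summing over $k$ and using $|n_Q|\lesssim\jy^{-2}$, we conclude that $u-\theta\,iQ\in\mE_0$.
\end{proof}

\end{document}
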